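# Laws of symmetric groups have superlinear length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial element of length at most $L$ in a free group lies outside a subgroup of index $O(L^{6/7}\log^7L)$. Consequently every nontrivial law of the symmetric group $S_n$ has length at least $n^{7/6-o(1)}$. The best previous bounds were linear. The proof adapts the method of Malestein and Putman of resolving intersections of curves in random double covers, and combines it with vector balancing.

## 1. Introduction

Let $F$ be the free group on a finite set $X$. For $1\ne w\in F$, let $D(w)$ be the least $n$ such that some homomorphism $F\to S_n$ does not kill $w$. Equivalently, $D(w)$ is the least index of a subgroup not containing $w$. Thus $w$ is a *law* for $S_n$ exactly when $D(w)>n$. Let $\alpha(n)$ be the length of the shortest nontrivial two-variable law for $S_n$.

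**Previous results.** The bound $D(w)\le |w|+1$ is classical. Buskin [4] proved $D(w)\le |w|/2+2$. The best bound to date, due to Beker, Milićević and Mrazović [2], is $D(w)\le \frac25|w|+O(1)$ in rank two, that is,
$$\alpha(n)\ge \tfrac52\,n-O(1).$$
They record that even the superlinearity of $\alpha(n)$ is open. Bradford and Thom [5, Problem 4.3] ask for new lower bounds, "say of the form $\Omega(n\log(n))$ or $\Omega(n^2)$". For the special words $uv^{-1}$ with $u,v$ positive, Robson [12] proved $D(w)=O(|w|^{1/2})$. In the other direction, Kozma and Thom [9] proved $\alpha(n)\le\exp(O(\log^4n\,\log\log n))$.

We prove superlinearity, with a power saving.

**Theorem 1.** *There is an absolute constant $C$ such that, for every $X$, every $L\ge2$ and every nontrivial $w\in F$ of length at most $L$,*
$$D(w)\le C\,L^{6/7}(\log L)^7 .$$

**Corollary 2.** *There is an absolute constant $c>0$ such that, for $n\ge2$, every nontrivial law for $S_n$, in any number of variables, has length at least $c\,n^{7/6}/(\log n)^9$.*

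Indeed, a law of length $L\le n^2$ satisfies $n<CL^{6/7}(2\log n)^7$. This answers the problem of Bradford and Thom in its $\Omega(n\log n)$ form. We do not obtain $\Omega(n^2)$.

**Method.** Malestein and Putman [11] distinguish two curves on a surface by passing to covers that resolve their intersections. Two intersection points, joined by an arc of each curve, determine a loop. If this loop is nonzero in mod 2 homology, a random double cover is nontrivial on it with probability exactly $1/2$. Null-homologous loops are treated separately. A first moment argument then resolves a constant fraction of the intersections, and one repeats logarithmically often.

We apply this scheme to the intersections of a word with itself. We cut $w$ into pieces and draw them independently in a random graph with far fewer than $|w|$ vertices. We seek a cover in which the endpoints of the pieces meet nothing else, since the pieces can then be glued back together.

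In a random double cover, the Malestein–Putman observation makes most crossings between pieces uncorrelated. This yields a height function under which each piece stays near height zero, except at its two ends. Banaszczyk's theorem [1] lets us scale the height function down while keeping it integral, and this produces the saving. Each round succeeds for half of the pieces. Nearly periodic parts of $w$ are handled separately, by rolling them up into cycles.

Gluing graphs for subwords, and rolling up powers of a generator, also appear in [2]. Choosing a cover so that a given walk avoids part of it is an idea used by Borodin, Ruzzo and Tompa [3].

All implied constants below are absolute.

## 2. Preliminaries

Graphs are directed, with edges labelled by $X$. A walk reads $x$ when it crosses an $x$-edge forwards, and $x^{-1}$ when it crosses it backwards. A graph is *folded* if each vertex has at most one outgoing and at most one incoming edge with each label. Partial injections of a finite set extend to permutations. Hence:

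> If a folded graph with $n$ vertices has a non-closed walk reading $w$, then $D(w)\le n$.

A word or walk of length $\ell$ has *positions* $0,\dots,\ell$ and *steps* $1,\dots,\ell$. Step $t$ goes from position $t-1$ to position $t$. An *interval* is a nonempty set $(a,b]$ of consecutive steps. Given a function $\omega$ on edges and an interval $J$ of a walk, $\omega(J)$ denotes the sum of $\omega$ over the steps of $J$, with sign $-1$ for backward steps.

A *corridor system* for nonempty reduced words $u_1,\dots,u_K$ is a folded graph with walks reading these words, such that each of the $2K$ endpoints is visited exactly once in total by all the walks. A disjoint union of corridor systems is a corridor system.

**Lemma 3.** *If $w=u_1\cdots u_K$ is reduced as written and $u_1,\dots,u_K$ have a corridor system with $n$ vertices, then $D(w)\le n$.*

*Proof.* Delete all unused edges, so that each endpoint has degree one. For $a<K$, identify the end of the $a$-th walk with the start of the next. The result is folded because $w$ is reduced, and it has a non-closed walk reading $w$. ∎

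We use the following case of Banaszczyk's theorem [1].

**Theorem 4.** *If $v_1,\dots,v_n\in\mathbb R^d$ have Euclidean norm at most $M$, there are signs $\varepsilon_i=\pm1$ with $\|\sum_i\varepsilon_iv_i\|_\infty=O(M\sqrt{\log 2d})$.*

The next statement follows by the standard halving argument (cf. [10]).

**Corollary 5.** *Under the same hypothesis, for every integer $k\ge0$ there is a set $P\subseteq\{1,\dots,n\}$ with*
$$\Big\|\sum_{i\in P}v_i-2^{-k}\sum_{i=1}^nv_i\Big\|_\infty=O\big(M\sqrt{\log 2d}\big).$$

*Proof.* Let $\Delta$ be the bound in Theorem 4. The vectors with sign $+1$ sum to half the total, up to an error of at most $\Delta/2$. Keep these vectors and repeat. After $k$ rounds the error is at most $\Delta(\frac12+\frac14+\cdots)\le\Delta$. ∎

## 3. Periodic words

An integer $q\ge1$ is a *period* of a word if any two of its letters at distance $q$ are equal. Write $\operatorname{per}(z)$ for the least period of a nonempty word $z$. Distinct occurrences of $z$ start at least $\operatorname{per}(z)$ apart, and $\operatorname{per}(z)\le|z|$. So
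$$z\text{ occurs at most } s/\operatorname{per}(z)\text{ times in a word of length at most }s. \tag{1}$$

Fix an integer $r\ge2$. Define the *cost* of a word $z$ by
$$\kappa(z)=\min\Big\{\sum_i\operatorname{per}(z_i)\ :\ z=z_1\cdots z_k,\ \ \operatorname{per}(z_i)<r\text{ for all }i\Big\}.$$
The empty word has cost $0$. Cost is subadditive, and appending a letter increases it by $0$ or $1$. If $\kappa(z)\ge r$, then $\operatorname{per}(z)\ge r$.

**Lemma 6 (pins).** *If $\kappa(z)\ge r$, one can mark $r$ steps of $z$, called pins, so that every factor containing $d$ pins has least period at least $d$.*

*Proof.* Mark $r$ of the steps at which the cost of the prefix increases. For a factor of least period at least $r$ there is nothing to prove. Appending a factor of least period $q<r$ raises the cost by at most $q$, so such a factor contains at most $q$ pins. ∎

**Lemma 7 (rolling).** *Let $u$ be a reduced word of length $\ell\ge1$.*

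*(a) Some folded graph with $O(\kappa(u)\log2\ell)$ vertices has a non-closed walk reading $u$.*

*(b) If $u=u'zu''$ with $\kappa(u'),\kappa(u'')\ge r$, then $u$ has a corridor system with $O\big((|u'|+|u''|+\kappa(z))\log2\ell\big)$ vertices.*

*Proof.* Let $\gamma$ be a path reading $u$ in the Cayley tree of $F$, with vertices $\gamma_0,\dots,\gamma_\ell$.

*A covering by subtrees.* Take an optimal factorization of $u$ in case (a), and of $z$ in case (b). A factor of least period $q$ and length at least $2q$ extends to a bi-infinite line in the tree whose label has period $q$. Give this line weight $q$. Cover all other factors, and $u',u''$ in case (b), by single edges of weight $1$. The total weight is at most $2\kappa(u)$ in case (a), and at most $|u'|+|u''|+2\kappa(z)$ in case (b).

Choose a minimal subfamily $A_1,\dots,A_k$ covering the edges of $\gamma$, ordered along $\gamma$. Let $q_i$ be the weight of $A_i$, and put $q_0=q_{k+1}=1$. By minimality, the subpaths $A_i\cap\gamma$ and $A_j\cap\gamma$ are disjoint when $|i-j|\ge2$. Three pairwise intersecting subtrees have a common point, so $A_i\cap A_j=\emptyset$ in that case.

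For $1\le i<k$, the intersection $O_i=A_i\cap A_{i+1}$ is a segment, possibly a point, that meets $\gamma$. Its length is less than $q_i+q_{i+1}$. This is clear if one of the two subtrees is an edge. For two lines it follows from the Fine–Wilf theorem [8]: bi-infinite words with periods $q,q'$ that agree on $q+q'$ consecutive letters are equal.

Put $O_0=\{\gamma_0\}$ and $O_k=\{\gamma_\ell\}$. For every $i$, the segments $O_{i-1}$ and $O_i$ of $A_i$ are disjoint.

*Rolling up a line.* Suppose $A_i$ is a line, and put $Q_i=q_{i-1}+q_i+q_{i+1}$. The positive distances between vertices of $O_{i-1}\cup O_i$ are at most $5\ell$. They lie in two ranges of $O(Q_i)$ consecutive integers, so only $O(Q_i/q_i)$ of these values are divisible by $q_i$.

By Chebyshev's estimate, the product of the primes up to $x$ grows exponentially in $x$. Hence some prime $p_i=O((Q_i/q_i)\log2\ell)$ divides none of these multiples of $q_i$. Let $C_i$ be the quotient of $A_i$ by the label-preserving translation of length $p_iq_i$. It is a folded cycle with $O(Q_i\log 2\ell)$ vertices, and $O_{i-1}\cup O_i$ embeds in it.

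If $A_i$ is an edge, put $C_i=A_i$.

*Gluing.* Form $\Gamma$ by gluing $C_i$ to $C_{i+1}$ along $O_i$ for $1\le i<k$. It has the required number of vertices.

A vertex of $\Gamma$ either lies in just one $C_i$, or lies in exactly two, $C_i$ and $C_{i+1}$, and comes from a vertex $y\in O_i$. In the second case its half-edges are the images of the half-edges of $A_i\cup A_{i+1}$ at $y$. Since the tree is folded, so is $\Gamma$.

The path $\gamma$ maps to a walk reading $u$. The image of $\gamma_0$ lies only in $C_1$, and the image of $\gamma_\ell$ lies only in $C_k$. They are also distinct when $k=1$, since $O_0\cup O_1$ embeds. This proves (a).

In case (b), no line contains the first edge of $\gamma$. Such a line would contain all of $u'$, forcing $\operatorname{per}(u')<r$. So $A_1$ is a single edge, and the image of $\gamma_0$ is visited only once. The same argument applies to $\gamma_\ell$. ∎

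## 4. Walks in a random graph

Choose independent uniform permutations $\pi_x\in S_N$ for $x\in X$. Let $G$ be the graph on $\{1,\dots,N\}$ with an $x$-edge from each $v$ to $\pi_x(v)$.

Let $W$ be the walk reading a fixed reduced word of length $1\le\ell\le N/2$, from a uniform starting vertex independent of $G$. Write $W(t)$ for its vertex at position $t$. For each fixed $t$, the vertex $W(t)$ is again uniform and independent of $G$.

An interval $(a,b]$ is *closed* if $W(a)=W(b)$. A step of an interval $J$ is *solitary in $J$* if no other step of $J$ uses the same edge, in either direction. Call $J$ *thin* if at least half of its steps are solitary in $J$. Call $W$ *thin* if all its intervals are thin.

Suppose steps $t<t'$ use the same edge. If their letters are equal, then $(t,t']$ is closed. If their letters are inverse, then $(t,t'-1]$ is closed, and it is nonempty because the word is reduced. Thus:

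$$\text{each such pair gives a closed interval, and each interval arises from at most two pairs.}\tag{2}$$

**Lemma 8.**

*(a) A fixed interval is both closed and thin with probability at most $4/N$.*

*(b) $W$ fails to be thin with probability $O(\ell\log(2\ell)/N)$.*

*(c) $W$ revisits $W(0)$ with probability $O(\ell\log(2\ell)/N)$.*

*Proof.* (a) Let $J=(a,b]$, fix $t\in J$, and condition on $W(a)=y$. Reveal the walk from $y$ that reads the letters $a+1,\dots,t-1$, ending at $y'$. Also reveal the walk from $y$ that reads the inverses of the letters $b,b-1,\dots,t+1$, ending at $y''$.

If $J$ is closed and $t$ is solitary in $J$, then the edge reading letter $t$ from $y'$ has not been revealed, and it leads to $y''$. This has conditional probability at most $1/(N-\ell)\le2/N$. Sum over $t\in J$ and divide by $|J|/2$.

(b) Suppose $I$ is a minimal interval that is not thin. More than $|I|/4$ pairs of its steps use the same edge. The closed intervals given by (2) are proper subintervals of $I$, so they are thin. Thus $I$ contains more than $|I|/8$ closed thin intervals.

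Let $2^{k-1}<|I|\le2^k$. Then $I$ lies in one of the $O(\ell/2^k)$ windows $(i2^k,(i+2)2^k]\cap(0,\ell]$, and this window contains more than $2^k/16$ closed thin intervals. By (a), the expected number in a given window is $O(4^k/N)$. By Markov's inequality, a given window has so many with probability $O(2^k/N)$. Sum over the windows and over the $O(\log2\ell)$ values of $k$.

(c) If $W$ is thin and revisits $W(0)$, then some interval $(0,b]$ is closed and thin. Apply (a) and (b). ∎

*Remark.* By (c), a nontrivial word of length $o(N/\log N)$ in random permutations has $o(N)$ fixed points with high probability. For length $o(\sqrt N)$ this is in [7, Theorem A.4]. The difficulty of controlling returns without requiring the walk to be injective is explained in [6, §3].

## 5. Resolving intersections at the endpoints

From now on $L$ is sufficiently large, and $o(\cdot)$ refers to $L\to\infty$. Put
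$$\Lambda=\lceil\log_2L\rceil,\qquad r=\lceil L^{2/7}\rceil,\qquad \sigma=\lceil L^{3/7}\rceil,\qquad s=r\sigma .$$
The cost $\kappa$ is defined using this $r$.

**Proposition 9.** *Let $u_1,\dots,u_K$ be reduced words of length at most $s$, with $K\le3r$. Suppose each is a concatenation of a head, a possibly empty middle, and a tail, where the head and tail each have length at most $\sigma$ and cost at least $r$. Then some subfamily of at least $K/2$ of the words has a corridor system with $O(\Lambda^6L^{6/7})$ vertices.*

*Proof.* Call the heads and tails *ends*. Choose $r$ pins in each end by Lemma 6. Put
$$N=\Lambda^6s,\qquad m=3r/\Lambda^6,\qquad\text{so that}\quad Ks/N\le m .$$

Let $G$ be the random graph of §4. Let $W_a$ be the walk reading $u_a$ from a uniform starting vertex, all choices being independent. Steps of different walks are regarded as distinct. Write $e_t$ for the edge used by step $t$, and $n_b(e)$ for the number of steps of $W_b$ that use the edge $e$.

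A *dyadic interval* is an interval $(i2^k,(i+1)2^k]$ of one of the walks. There are $O(L)$ of them. Each step lies in at most $\Lambda$ dyadic intervals, and each interval is a disjoint union of at most $2\Lambda$ of them.

### Step 1. Usable pins

Call a pin $j$ of $u_a$ *usable* if
$$n_a(e_j)=1\qquad\text{and}\qquad \sum_{b\ne a,\ W_b\text{ thin}}n_b(e_j)^2\le400\,m .\tag{3}$$

If the first condition fails, then $W_a$ visits the vertex $W_a(j)$ at another position. By Lemma 8(c), applied forwards and backwards from position $j$, this has probability $O(s\Lambda/N)=o(1)$.

For the second condition, (2) and Lemma 8(a) give
$$\mathbb E\Big[\mathbf 1_{W_b\text{ thin}}\sum_e n_b(e)^2\Big]\le s+\frac{16s^2}{N}\le2s .$$
Given $G$ and the other walks, $e_j$ is uniform among the $N$ edges with its label. So the sum in (3) has expectation at most $2Ks/N\le2m$.

Each pin is therefore unusable with probability at most $1/200+o(1)\le1/100$. Let $P_I$ be the set of usable pins in an end $I$. By Markov's inequality,
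$$\mathbb P\big(|P_I|<r/2\big)\le1/50.\tag{4}$$

### Step 2. A random double cover

Independently choose a uniform function $c:E(G)\to\mathbb F_2$. It defines a double cover $\widetilde G$: an edge $e$ from $v$ to $v'$ has lifts $(e,i)$ from $(v,i)$ to $(v',i+c(e))$, for $i\in\mathbb F_2$. Lift every walk, starting on sheet $0$.

If the lift of step $t$ uses $(e_t,i_t)$, put $\chi_t=(-1)^{i_t}$ for a forward step and $\chi_t=-(-1)^{i_t}$ for a backward step. For a pin $j$, define $\omega_j:E(\widetilde G)\to\mathbb Z$ by
$$\omega_j(e_j,i)=\chi_j(-1)^i,$$
and let $\omega_j$ vanish on all other edges. For an interval $J$ of a lifted walk,
$$\omega_j(J)=\sum_{t\in J,\ e_t=e_j}\chi_j\chi_t .\tag{5}$$
In particular, step $j$ itself contributes $+1$.

For an end $I$ of $u_a$, define a vector $V_I$ indexed by the dyadic intervals. If $J$ belongs to a thin walk $W_b$ with $b\ne a$, put
$$V_I(J)=\sum_{j\in P_I}\omega_j(J).$$
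Otherwise put $V_I(J)=0$.

**Claim.** $\mathbb E\|V_I\|_2^2=O(r^2/\Lambda^4)$.

First fix $G$ and the walks in $G$. This determines which walks are thin and which pins are usable. Expand $V_I(J)^2$ using (5). Each term is $\chi_j\chi_t\chi_{j'}\chi_{t'}$, where $j,j'\in P_I$, the steps $t,t'$ belong to one thin walk $W_b$ with $b\ne a$, and $e_t=e_j$, $e_{t'}=e_{j'}$.

Put $\tau(t)=t-1$ for a forward step and $\tau(t)=t$ for a backward step. At position $\tau(t)$ the walk is at the source of $e_t$. Let $Z$ be the mod 2 sum of the edges of $W_a$ between $\tau(j)$ and $\tau(j')$, and those of $W_b$ between $\tau(t)$ and $\tau(t')$. This is the cycle formed by the two arcs joining the two crossings, and
$$\chi_j\chi_t\chi_{j'}\chi_{t'}=\pm(-1)^{c(Z)},$$
with a sign that does not depend on $c$. As in [11], if $Z\ne0$ then $c(Z)$ is uniform, so the term has mean zero.

It remains to count the terms with $Z=0$. Thinness of $W_b$ has two consequences.

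* Every solitary edge of the arc of $W_b$ must occur in the arc of $W_a$, which has length at most $\sigma$. Hence $|\tau(t)-\tau(t')|\le2\sigma$.
* Given $j,j',t$, the position $\tau(t')$ is unique. Two such positions would bound an interval of $W_b$ using every edge an even number of times, and such an interval is not thin. So there are at most two choices of $t'$.

For arbitrary pins $j,j'$ of $I$ and a step $t$ of $W_b$ with $b\ne a$, let $\mathcal E(j,j',t)$ be the event that
$$W_a(\tau(j))=W_b(\tau(t))\quad\text{and}\quad W_a(\tau(j'))=W_b(\theta)\ \text{ for some }\theta\text{ with }|\theta-\tau(t)|\le2\sigma .$$
Each step lies in at most $\Lambda$ dyadic intervals, so
$$\mathbb E\|V_I\|_2^2\le2\Lambda\sum_{j,j',t}\mathbb P\big(\mathcal E(j,j',t)\big).\tag{6}$$

For every $G$, the first equality in $\mathcal E$ has probability $1/N$. Conditional on that equality, $G$ retains its distribution, and the common vertex $y$ is uniform and independent of $G$.

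Let $g\in F$ be the element read along $u_a$ from position $\tau(j)$ to position $\tau(j')$, backwards if necessary. Let $\Sigma$ be the segment of the Cayley tree consisting of the elements read along $u_b$ from $\tau(t)$ to the positions within distance $2\sigma$ of it. Neither $g$ nor $\Sigma$ is random. The second equality in $\mathcal E$ says that $yg=yh$ for some $h\in\Sigma$. There are two cases.

*Case $g\notin\Sigma$.* The two geodesics from $g$ to the endpoints of $\Sigma$ cover $\Sigma$ and have length at most $3\sigma$. So one of two fixed reduced words, read from $yg$, revisits its starting vertex. The vertex $yg$ is uniform and independent of $G$. By Lemma 8(c), $\mathbb P(\mathcal E)=O(\sigma\Lambda/N^2)$. There are at most $r^2Ks$ triples, so their total contribution to the sum in (6) is
$$O\big(r^2Ks\,\sigma\Lambda/N^2\big)=O(mr\Lambda),$$
using $r\sigma\le N$.

*Case $g\in\Sigma$.* Here we use $\mathbb P(\mathcal E)\le1/N$ and count the triples. Let $d$ be the number of pins strictly between $j$ and $j'$. If $d\ge1$, then $\operatorname{per}(g)\ge d$ by Lemma 6. Moreover, in $u_b$ either an occurrence of $g$ starts at $\tau(t)$, or an occurrence of $g^{-1}$ ends there. Each position is $\tau(t)$ for at most two steps. By (1), there are at most $4Ks/d$ choices of $t$. If $d=0$, there are at most $Ks$ choices. These triples contribute at most
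$$\frac{4Ks}{N}\sum_{j,j'}\frac1{\max(d,1)}=O(mr\Lambda).$$

Thus (6) is $O(mr\Lambda^2)=O(r^2/\Lambda^4)$, which proves the claim.

### Step 3. Selecting half of the walks

By the claim and Markov's inequality, there is an absolute constant $C_1$ such that $\|V_I\|_2>C_1r/\Lambda^2$ with probability at most $1/50$. *Select* the walk $W_a$ if all of the following hold.

1. $W_a$ is thin.
2. Both of its ends $I$ satisfy $|P_I|\ge r/2$ and $\|V_I\|_2\le C_1r/\Lambda^2$.
3. Each endpoint of $W_a$ is visited only once by $W_a$, and is not visited by the head or tail of any other walk.

Condition 1 fails with probability $o(1)$, by Lemma 8(b). Condition 2 fails with probability at most $4/50$, by (4) and the choice of $C_1$. Condition 3 fails with probability $O(s\Lambda/N+K\sigma/N)=o(1)$, by Lemma 8(c) and the independence of the starting vertices.

The expected number of selected walks therefore exceeds $K/2$. Fix an outcome with at least $K/2$ selected walks. From now on we consider only the selected walks and their ends, pins and intervals. Deleting the other coordinates does not increase the norms of the vectors $V_I$.

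### Step 4. A small integral height function

By Theorem 4, there are signs $\varepsilon_I$ with
$$\Big\|\sum_I\varepsilon_IV_I\Big\|_\infty=O(r/\Lambda^{3/2}).$$
Put $\omega=\sum_I\varepsilon_I\sum_{j\in P_I}\omega_j$. For an interval $J$ of $W_a$, define
$$\rho(J)=\sum_{I\text{ an end of }u_a}\varepsilon_I\,|P_I\cap J| .$$

By (5) and the first condition in (3), the pins of $u_a$ contribute exactly $\rho(J)$ to $\omega(J)$. If $J$ is dyadic, the remaining pins contribute $\sum_I\varepsilon_IV_I(J)$. Splitting an arbitrary interval into at most $2\Lambda$ dyadic intervals gives
$$\omega(J)=\rho(J)+O(r/\Lambda^{1/2}).\tag{7}$$

We now scale $\omega$ down. For $j\in P_I$, consider the vector $(\varepsilon_I\omega_j(J))_J$, indexed by the dyadic intervals. Dyadic intervals of a given length are disjoint, and all selected walks are thin. So (3) and (5) bound the squared norm of this vector by
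$$\Lambda\sum_b n_b(e_j)^2\le\Lambda(400m+1)=O(r/\Lambda^5).$$

Choose $k\ge0$ such that $B=2^{-k}r$ lies in $[\sqrt r,2\sqrt r)$. By Corollary 5, the sum $\omega'$ of some subfamily of the functions $\varepsilon_I\omega_j$ satisfies
$$\omega'(J)=2^{-k}\omega(J)+O(\sqrt r/\Lambda^2)$$
for every dyadic $J$. For an arbitrary interval the error is $O(\sqrt r/\Lambda)$. The function $\omega'$ is integer valued, and by (7),
$$\omega'(J)=\frac Br\,\rho(J)+o(B)\tag{8}$$
uniformly over all intervals $J$ of selected walks.

### Step 5. The corridor system

Form the infinite cyclic cover of $\widetilde G$ defined by $\omega'$. Its vertices are pairs $(v,h)$, where $h\in\mathbb Z$ is the *height*. An edge $e$ from $v$ to $v'$ lifts to edges from $(v,h)$ to $(v',h+\omega'(e))$. This graph is folded.

Lift each selected walk so that the last position of its head has height $0$. By (8) and $r/2\le|P_I|\le r$:

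* throughout its middle, $|h|\le B/10$;
* at its two endpoints, $|h|\ge B/3$;
* everywhere, $|h|\le2B$.

The union of these lifted walks is a folded graph with at most
$$2N(4B+1)=O(\Lambda^6r^{3/2}\sigma)=O(\Lambda^6L^{6/7})$$
vertices.

Suppose an endpoint is visited a second time. Projecting to $G$ and using condition 3, we see that this visit lies in the middle of another walk. Its height then has absolute value at most $B/10$, whereas the endpoint has $|h|\ge B/3$. This is impossible, so the union is a corridor system. ∎

Apply Proposition 9 repeatedly to the words that remain, and take the disjoint union of the resulting graphs. After $O(\Lambda)$ rounds no word remains. This gives:

**Corollary 10.** *Under the hypotheses of Proposition 9, the whole family has a corridor system with $O(\Lambda^7L^{6/7})$ vertices.*

## 6. Proof of Theorem 1

The function $D$ is invariant under conjugation, and $D(w)\le|w|+1$. So we may assume that $w$ is cyclically reduced and has length exactly $L$, with $L$ large.

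Divide $w$ into $\lceil L/\sigma\rceil$ consecutive *cells* of length at most $\sigma$. Call a cell *rich* if its cost is at least $2r$, and *poor* otherwise. The poor cells have total cost at most
$$2r\lceil L/\sigma\rceil=O(L^{6/7}).\tag{9}$$
If every cell is poor, subadditivity and Lemma 7(a) give $D(w)=O(\Lambda L^{6/7})$. Assume therefore that some cell is rich.

In each rich cell, place a *cut point* at the first position where the prefix of the cell has cost $r$. By subadditivity, both parts of the cell have cost at least $r$. Rotate $w$ cyclically so that it starts and ends at a cut point. It remains reduced.

Now split $w$ greedily into pieces. From the current cut point, advance to the farthest later cut point within distance $s$. If there is none, advance to the next cut point. Any two consecutive pieces have total length greater than $s$. Since $rs\ge L$, the number of pieces is at most $2L/s+1\le3r$.

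Every piece begins with the second part of a rich cell and ends with the first part of a rich cell. These form a head and a tail that do not overlap, each of length at most $\sigma$ and cost at least $r$.

By Corollary 10, the pieces of length at most $s$ have a corridor system with $O(\Lambda^7L^{6/7})$ vertices.

A piece longer than $s$ joins consecutive cut points, so its middle consists of poor cells. Apply Lemma 7(b) to each such piece. By (9), the resulting corridor systems have in total
$$O\big(\Lambda(r\sigma+L^{6/7})\big)=O(\Lambda L^{6/7})$$
vertices.

The disjoint union of these graphs is a corridor system for all the pieces. Lemma 3 gives $D(w)=O(L^{6/7}\log^7L)$. ∎

## References

1. W. Banaszczyk, *Balancing vectors and Gaussian measures of $n$-dimensional convex bodies*, Random Structures Algorithms 12 (1998), 351–360.
2. A. Beker, L. Milićević and R. Mrazović, *A note on the shortest law for the symmetric group*, arXiv:2607.08557 (2026).
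3. A. Borodin, W. L. Ruzzo and M. Tompa, *Lower bounds on the length of universal traversal sequences*, J. Comput. System Sci. 45 (1992), 180–203.
4. N. V. Buskin, *Economical separability in free groups*, Sib. Math. J. 50 (2009), 603–608.
5. H. Bradford and A. Thom, *Short laws for finite groups and residual finiteness growth*, Trans. Amer. Math. Soc. 371 (2019); arXiv:1701.08121.
6. S. Eberhard, *The trivial lower bound for the girth of $S_n$*, arXiv:1706.09972.
7. S. Eberhard and U. Jezernik, *Babai's conjecture for high-rank classical groups with random generators*, Invent. Math. 227 (2022); arXiv:2005.09990.
8. N. J. Fine and H. S. Wilf, *Uniqueness theorems for periodic functions*, Proc. Amer. Math. Soc. 16 (1965), 109–114.
9. G. Kozma and A. Thom, *Divisibility and laws in finite simple groups*, Math. Ann. 364 (2016), 79–95.
10. L. Lovász, J. Spencer and K. Vesztergombi, *Discrepancy of set-systems and matrices*, European J. Combin. 7 (1986), 151–160.
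11. J. Malestein and A. Putman, *Pseudo-Anosov dilatations and the Johnson filtration*, arXiv:1307.6226.
12. J. M. Robson, *Separating words with machines and groups*, RAIRO Inform. Théor. Appl. 30 (1996), 81–86.
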